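\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\GG}{\mathbb G}
\newcommand{\Sp}{\mathbb S}
\newcommand{\EE}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Bt}{Beta}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp trace inequalities on groups of Heisenberg type]
{An extension problem and sharp trace inequalities of all orders on groups of Heisenberg type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the trace inequality of Frank, Gonz\'alez, Monticelli and Tan to every group of
Heisenberg type and every order for which the conformal fractional sub-Laplacian is positive.
For all but finitely many of these groups we find the sharp constant and all optimizers of the
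resulting Sobolev trace inequality, in this whole range of orders. The main step is a sharp
Hardy--Littlewood--Sobolev inequality, valid for all exponents, whose proof does not require
the extension space to be symmetric.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Frank, Gonz\'alez, Monticelli and Tan \cite{FGMT} found the CR counterpart of the
Caffarelli--Silvestre extension \cite{CS}. For $0<\gamma<1$ they realized the CR fractional
sub-Laplacian of order $2\gamma$ on the Heisenberg group as a Dirichlet-to-Neumann map, and they
proved a sharp trace inequality for the energy of the extension. With the theorem of Frank and
Lieb \cite{FL}, this gave a sharp Sobolev trace inequality and its optimizers. Here we study
these three statements for all admissible orders and on the groups of Heisenberg type of
Kaplan \cite{Ka}. Most of these groups are not boundaries of symmetric spaces \cite{CDKR}.

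Let $J_1,\dots,J_k$ be skew-symmetric $2n\times2n$ matrices with $J_iJ_j+J_jJ_i=-2\delta_{ij}$.
The associated group of Heisenberg type is $\GG=\R^{2n}\times\R^k$, with points $\xi=(v,t)$ and
product
$$(v,t)\circ(v',t')=\big(v+v',\ t+t'+(\la J_jv,v'\ra)_{j=1}^k\big).$$
We put $m=n+k$, so that $2m$ is the homogeneous dimension, and
$$X_i=\partial_{v_i}+\sum_j(J_jv)_i\,\partial_{t_j},\qquad L=-\frac12\sum_iX_i^2,\qquad
|T|=(-\Delta_t)^{1/2}.$$
The conformal fractional sub-Laplacian is
\begin{equation}\label{symbol}
P_\gamma=(2|T|)^\gamma\,
\frac{\Gamma\big(\frac{1+\gamma}2+\frac L{2|T|}\big)}{\Gamma\big(\frac{1-\gamma}2+\frac L{2|T|}\big)}.
\end{equation}
For $k=1$ this is $2^{-\gamma}$ times the operator of \cite{FGMT}. The spectrum of $L/|T|$ is
$\{n,n+2,\dots\}$. Hence, for $\gamma>0$, the operator $P_\gamma$ is positive definite exactly
when $\gamma<n+1$. In this range let $\dot S^\gamma$ be the completion of $C_0^\infty(\GG)$ for
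the form $a_\gamma[f]=\int fP_\gamma f\,d\xi$, and let $\dot S^{-\gamma}$ be its dual. Functions
are real-valued. We write
$$N=\lfloor\gamma\rfloor+1,\qquad \nu=N-\gamma,\qquad \Omega=\GG\times(0,\infty)\ni(\xi,q).$$

\begin{Thm}\label{thm1}
Let $0<\gamma<n+1$ and $f\in\dot S^\gamma$. The problem
\begin{equation}\label{ext}
\big(q\partial_{qq}+(1-\gamma)\partial_q+q\Delta_t-L\big)U=0\ \text{ in }\Omega,
\qquad U(\cdot,0)=f,
\end{equation}
has exactly one solution $U=\mathcal E_\gamma f$ in the energy space $\dot{\mathcal H}^\gamma$
defined below, and
\begin{equation}\label{DN}
P_\gamma f=\frac{\Gamma(\gamma)}{\Gamma(\nu)}\lim_{q\to0}q^\nu(-\partial_q)^NU
\qquad\text{in }\dot S^{-\gamma}.
\end{equation}
\end{Thm}

To define the energy, let $\mathcal L=L-q\partial_{qq}-\nu\partial_q-q\Delta_t$ and
$$\mathcal A_\gamma[U]=\int_\Omega U\prod_{l=1}^N\big(\mathcal L+(N+1-2l)|T|\big)U\;
q^{\nu-1}\,dq\,d\xi .$$
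Only even powers of $|T|$ survive in the product, so the energy is local. For $\gamma<1$ it is
$\int q^{1-\gamma}(|\partial_qU|^2+|\nabla_tU|^2)+\frac12q^{-\gamma}\sum|X_iU|^2$, which for
$k=1$ is a multiple of the energy in \cite{FGMT}. We will see that $\mathcal A_\gamma$ is
positive. Let $\dot{\mathcal H}^\gamma$ be the corresponding completion of
$C_0^\infty(\GG\times[0,\infty))$.

\begin{Thm}\label{thm2}
Let $0<\gamma<n+1$. The map $U\mapsto U(\cdot,0)$ extends to a bounded operator
$\mathcal T:\dot{\mathcal H}^\gamma\to\dot S^\gamma$, and
$$\mathcal A_\gamma[U]\ge\frac{\Gamma(\nu)\Gamma(N)}{\Gamma(\gamma)}\,a_\gamma[\mathcal TU],$$
with equality exactly for $U=\mathcal E_\gamma f$, $f\in\dot S^\gamma$.
\end{Thm}

Our main result is the sharp Sobolev form of this inequality. Put
$$\zeta(\xi)=(\tfrac12|v|^2,t)\in\R^{k+1},\qquad w(\xi,\xi')=\zeta(\xi'^{-1}\circ\xi),\qquad
A(\xi)=(1+\tfrac12|v|^2)^2+|t|^2 .$$

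\begin{Thm}\label{thm3}
There is an absolute constant $n_0$ with the following property. For every group of Heisenberg
type with $n\ge n_0$, every $0<\gamma<n+1$ and $2^*=\frac{2m}{m-\gamma}$,
\begin{equation}\label{sob}
a_\gamma[f]\ge S_\gamma\|f\|_{2^*}^2,\qquad
\mathcal A_\gamma[U]\ge\frac{\Gamma(\nu)\Gamma(N)}{\Gamma(\gamma)}\,S_\gamma\|\mathcal TU\|_{2^*}^2
\end{equation}
for all $f\in\dot S^\gamma$ and $U\in\dot{\mathcal H}^\gamma$, where
$$S_\gamma=2^\gamma\,|\Sp^{2n+k}|^{\gamma/m}\,
\frac{\Gamma(\frac{m+\gamma}2)\Gamma(\frac{n+1+\gamma}2)}
{\Gamma(\frac{m-\gamma}2)\Gamma(\frac{n+1-\gamma}2)}.$$
Equality holds in the first inequality exactly when $f=A^{-(m-\gamma)/2}$, up to a left
translation, a dilation and a constant factor. It holds in the second exactly when
$U=\mathcal E_\gamma f$ for such an $f$.
\end{Thm}

The constant $n_0$ depends neither on $k$ nor on $\gamma$. Each $n$ admits only finitely many
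groups up to isomorphism, so only finitely many groups are left out. We deduce
Theorem \ref{thm3} from the following Hardy--Littlewood--Sobolev inequality. The gauge distance
is $|w|^{1/2}$, so it covers every exponent between $0$ and the homogeneous dimension.

\begin{Thm}\label{thm4}
Let $n\ge n_0$, $0<\alpha<m/2$ and $p=\frac m{m-\alpha}$. Then for all $\varphi\in L^p(\GG)$,
\begin{equation}\label{HLS}
\iint\frac{\varphi(\xi)\varphi(\xi')}{|w(\xi,\xi')|^{2\alpha}}\,d\xi\,d\xi'
\le c_\alpha|\Sp^{2n+k}|^{2\alpha/m}\|\varphi\|_p^2,\qquad
c_\alpha=\frac{\Gamma(m-2\alpha)\,\Gamma(n+\frac{k+1}2)}
{\Gamma(m-\alpha)\,\Gamma(n+\frac{k+1}2-\alpha)}.
\end{equation}
Equality holds exactly when $\varphi=A^{\alpha-m}$, up to a left translation, a dilation and a
constant factor.
\end{Thm}

Let us compare these statements with earlier work. Problem \eqref{ext} on groups of Heisenberg
type was solved by Roncal and Thangavelu \cite{RT}; see also \cite{MOZ}. Theorem \ref{thm1} is
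a version of their result adapted to the energy space. Flynn, Lu and Yang \cite{FLY} proved
sharp trace inequalities of higher noninteger order on the Heisenberg group, with a full set of
boundary operators. Theorem \ref{thm2} is a simple analogue for general $\GG$.

The difficulty lies in Theorems \ref{thm3} and \ref{thm4}. Frank and Lieb \cite{FL} proved
\eqref{HLS} for $k=1$ and raised the question for groups of Heisenberg type. Christ, Liu and
Zhang \cite{CLZ1,CLZ2} treated the quaternionic and octonionic Heisenberg groups for
$\alpha\ge(k-1)/2$. These proofs diagonalize the kernel by means of a compact group that acts
transitively on the boundary sphere. In general there is no such group, and the results in the
literature stop at $\gamma=1$. The sharp constant is due to Q.~Yang \cite{QY} for $\gamma=1$.
For $0<\gamma<1$ it is due to Wang and Yang \cite{WY}, who also obtained the trace inequality.
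Z.~Yang \cite{ZY} found all optimizers for $\gamma=1$. These three papers use that $a_\gamma$ is
a Dirichlet form, which is false for $\gamma>1$.

We prove Theorem \ref{thm4} by induction on $\alpha$, in steps of $1/2$. The second variation
argument of \cite{FL}, in the subcritical form of Hang and Wang \cite{HW} and with the test
functions of \cite{QY}, multiplies the kernel by the squared chordal distance of a round sphere.
The new idea is to compare this product with the kernel of exponent $\alpha-1/2$. The inequality
for that exponent gains $1/m$ times the entropy of a maximizer. The two kernels differ by a
relative amount of order $k/m$, so a bound on the size of the difference is not enough. We show
that the difference is much smaller as an operator, and that concentration can use up at most
about three quarters of the gain.

Section \ref{sec-prelim} contains the geometry. Theorems \ref{thm1} and \ref{thm2} are proved in
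Section \ref{sec-ext}. Section \ref{sec-sub} contains the induction step, and
Section \ref{sec-sharp} completes the proofs. The limits of the method are discussed in
Section \ref{sec-further}.

\section{Preliminaries}\label{sec-prelim}

Except in Section \ref{sec-ext}, we assume that $n$ is large. The letters $C,c$ denote positive
absolute constants, and $o(1)$ tends to zero as $n\to\infty$, uniformly in $\GG$ and $\alpha$.
By the Radon--Hurwitz theorem,
$$k\le2\log_2(2n)+1 .$$
If $Z$ has the law $\Bt(a,b)$, then $\EE Z^j=(a)_j/(a+b)_j\le(a)_j/(a+b)^j$. Hence
\begin{equation}\label{beta}
\EE e^{\lambda Z}\le\Big(1-\frac\lambda{a+b}\Big)^{-a},\qquad0\le\lambda<a+b .
\end{equation}
We also use two standard concentration bounds. Such a $Z$ differs from its mean by more than $s$
with probability at most $2e^{-c(a+b)s^2}$. A Gamma variable of shape at most $2n$ differs from
its mean by more than $s\le n$ with probability at most $2e^{-cs^2/n}$.

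\subsection{The Cayley transform}

We identify $e=(e^0,\dots,e^k)\in\R^{k+1}$ with the matrix $e^0+\sum e^jJ_j$, and write $\bar e$
for its transpose. Then $e\bar e=|e|^2$. A prime indicates evaluation at a second point $\xi'$.
The group law gives
\begin{equation}\label{w}
e\cdot w=e\cdot(\zeta+\bar\zeta')-\la v,ev'\ra,\qquad e\in\R^{k+1}.
\end{equation}
Let $W=1+\zeta$, so that $A=|W|^2$. The Cayley transform \cite{CDKR} is
$$\omega=(u,b)=\big(\sqrt2\,W^{-1}v,\ 1-2W^{-1}\big)\in\Sp^{2n+k}\subset\R^{2n}\times\R^{k+1}.$$
The map $\zeta\mapsto b$ is a M\"obius map from a half-space onto the unit ball. Its Jacobian is
$(2/A)^{k+1}$, and $1-|b|^2=2|v|^2/A$. For fixed $\zeta$ the map $v\mapsto u$ is a similarity.
It follows that $\omega$ carries $2^mA^{-m}d\xi$ to the surface measure. We identify $\GG$ with
the sphere and denote the normalized surface measure by $\sigma$. Norms and pairings of functions
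on the sphere refer to $\sigma$, and a kernel is identified with its integral operator.

For $0\le\alpha<m/2$ we set
$$D=\frac{4|w|^2}{AA'},\qquad K_\alpha=\frac{D^{-\alpha}}{c_\alpha},\qquad
p=\frac m{m-\alpha},\qquad r=p-1=\frac\alpha{m-\alpha}.$$
The substitution $\varphi=fA^{\alpha-m}$ turns \eqref{HLS} into
\begin{equation}\label{HLSs}
\la f,K_\alpha f\ra\le\|f\|_p^2 .
\end{equation}
For $o=(\xi_0,q)\in\Omega$ let $A_o=|q+w(\cdot,\xi_0)|^2/q$. The functions $A_o^{\alpha-m}$ are
the images of $A^{\alpha-m}$ under the left translations and the $L^p$-isometric dilations.
By \eqref{w},
\begin{equation}\label{deriv}
\partial_{v_0}\log A_o=-\sqrt2\,u,\qquad\partial_{(q,t_0)}\log A_o=-b\qquad\text{at }o=(0,1).
\end{equation}

\subsection{The chordal distance and the gauge distance}

We need to compare $\sqrt D$ with $x=1-\omega\cdot\omega'$. Define $\chi$ by
$$x=(1+\chi)\sqrt D .$$
Choose an orthonormal basis $e_0,\dots,e_k$ of $\R^{k+1}$ with
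$e_0=(\zeta+\bar\zeta')/|\zeta+\bar\zeta'|$, and put
$$\Psi(e)=\frac{\bar WeW'}{\sqrt{AA'}},\qquad d=\frac{2|\zeta+\bar\zeta'|}{\sqrt{AA'}}.$$
These objects depend only on $(b,b')$, and $\Psi(e)\Psi(e)^T=|e|^2$. Expanding
$\bar W(W+\bar W'-2)W'$ gives $d\,\Psi(e_0)=1-b\bar b'$. Let $\perp$ denote the component
orthogonal to $b$. The matrix $b\bar b'_\perp$ is skew-symmetric and a multiple of an orthogonal
matrix. Therefore
$$\Psi(e_0)=\cos\phi+I\sin\phi,\qquad d\cos\phi=1-b\cdot b',\qquad d\sin\phi=|b||b'_\perp|,$$
with $I$ orthogonal and skew-symmetric. In particular $d^2=|b-b'|^2+|u|^2|u'|^2$. Put
$$y=\la u,\Psi(e_0)u'\ra,\quad Y=\big(\la u,\Psi(e_j)u'\ra\big)_{j=1}^k,\quad
y_*=\la u,\Psi(e_0)Iu'\ra,\quad h=d-y\ge0 .$$
From \eqref{w} and $\la u,u'\ra=y\cos\phi-y_*\sin\phi$ we obtain
\begin{equation}\label{Dx}
D=h^2+|Y|^2,\qquad x=h\cos\phi+y_*\sin\phi .
\end{equation}
The functions $y$, $|Y|$, $y_*$ and $\chi$ are symmetric in $(\xi,\xi')$.

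\begin{Lem}\label{geom}
Let $0\le\alpha<m/2$, and fix $\xi$ with $u\ne0$, $b\ne0$. Then $K_\alpha(\xi,\xi')\,d\sigma(\xi')$
is a probability measure. With respect to it there are random variables $\eta\in[0,1]$,
$\varepsilon\ge0$ and $\beta$ such that
\begin{enumerate}
\item[(i)] $\chi\le\eta\min(|b|,|b'|)$ and $\EE[e^{0.95\,n\eta^2}\,|\,b']\le C^k$;
\item[(ii)] $|\chi|+|Y|^2+y_*^2+|h-2\beta|\le C\varepsilon^2$ and $\EE e^{cn\varepsilon^2}\le C^k$;
\item[(iii)] $\beta$ has the law $\Bt(m-2\alpha,n)$.
\end{enumerate}
\end{Lem}

\begin{proof}
The vectors $\Psi(e_j)^Tu$, $0\le j\le k$, are orthogonal and have length $|u|$. The vector
$I^T\Psi(e_0)^Tu$ has the same length and is orthogonal to the first of them. So, for each $b'$,
there are orthonormal coordinates $a_0,\dots,a_{2n-1}$ of $u'$ with
$$y=|u|a_0,\qquad Y=|u|(a_1,\dots,a_k),\qquad y_*^2\le|u|^2(a_1^2+\dots+a_{k+1}^2).$$
Under $\sigma$, the point $(a,b')$ is uniformly distributed on the sphere.

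We begin with (ii) and (iii). Let $\hat b=b/|b|$. The vector $\hat b-|b|b'$ has length $d$ and
makes the angle $\phi$ with $\hat b$. Choose an orthogonal matrix $O$, depending on $b'$, that
maps $(d,0,\dots,0)$ to this vector. Put
$$\tilde a=O(a_0,\dots,a_k),\qquad z=|b|b'+|u|\tilde a,\qquad\tilde z=|u|b'-|b|\tilde a .$$
Then $(z,\tilde z,a_{k+1},\dots,a_{2n-1})$ is again uniformly distributed under $\sigma$.
Moreover $\hat b-z=O(h,-Y)$, so $D=|\hat b-z|^2\le4$.

The density of $z$ under $\sigma$ is proportional to $(1-|z|^2)^{n-1}$. Let $\theta$ be the angle
between $\hat b-z$ and $\hat b$, and define $\beta\in(0,1)$ by $\sqrt D=2\beta\cos\theta$. In
these variables $D^{-\alpha}d\sigma$ has the density
$$\mathrm{const}\cdot2^{-2\alpha}\,\beta^{m-2\alpha-1}(1-\beta)^{n-1}
\cos^{m+n-2\alpha-1}\theta\,\sin^{k-1}\theta ,$$
where the constant does not depend on $\alpha$. By the duplication formula its total mass is
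$c_\alpha$. This proves the first assertion and (iii). It also shows that $\sin^2\theta$ has the
law $\Bt(\frac k2,\frac{m+n}2-\alpha)$, whose second parameter exceeds $n/2$. Define
$$\varepsilon^2=\sin^2\theta+\frac{|\tilde z_\perp|^2+a_{k+1}^2}{1-|z|^2}.$$
The last quotient is independent of $z$ and has the law $\Bt(\frac{k+1}2,n-\frac{k+1}2)$. Thus
\eqref{beta} gives $\EE e^{cn\varepsilon^2}\le C^k$.

Next we use $b'=|b|z+|u|\tilde z$ and the elementary bounds $|u|^2\le2d$, $\sqrt D\le2d$ and
$1-|z|^2\le2\sqrt D$. They give
$$d\sin\phi+|u||a_{k+1}|\le|z_\perp|+|u||\tilde z_\perp|+|u||a_{k+1}|
\le C\varepsilon(d\sqrt D)^{1/2}.$$
In particular $\sin\phi\le C\varepsilon$. The sine of the angle between $\hat b-z$ and
$\hat b-|b|b'$ is $|Y|/\sqrt D$, so $|Y|/\sqrt D\le\sin\theta+\sin\phi\le C\varepsilon$. Hence
$|y_*|\le C\varepsilon(d\sqrt D)^{1/2}$ and $|y_*|\sin\phi\le C\varepsilon^2\sqrt D$. Now (ii)
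follows from \eqref{Dx}.

For (i), put $\eta^2=\sum_1^{k+1}a_j^2\big/\sum_1^{2n-1}a_j^2$ and $R^2=|u|^2|u'|^2-y^2$. Then
$$|y_*|\le\eta R,\qquad d\sin\phi\le\min(|b|,|b'|)\,|b-b'|,\qquad 2R|b-b'|\le d^2-y^2\le2dh .$$
So $x\le h(1+\eta\min(|b|,|b'|))$, which is the pointwise bound. Now condition on $(b',a_0)$.
Under $\sigma$ the variable $\eta^2$ has the law $\Bt(\frac{k+1}2,n-1-\frac k2)$, and
\eqref{beta} applies. Write $\eta^2=Z+(1-Z)Z'$ with $Z=|Y|^2/R^2$; then $Z'\in[0,1]$ is
independent of $Z$. The weight $D^{-\alpha}$ is a nonincreasing function of $Z$. By Chebyshev's
association inequality, it can only lower the expectation of $e^{0.95n\eta^2}$.
\end{proof}

\begin{Lem}\label{first}
We have $K_\alpha1=1$ and $K_\alpha\omega=r\omega$. If $p<s\le2$, then every kernel bounded in
modulus by a multiple of $K_\alpha$ is compact from $L^s$ to $L^{s'}$.
\end{Lem}

\begin{proof}
The identity $K_\alpha1=1$ of Lemma \ref{geom}, translated and dilated, says that
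\begin{equation}\label{bubble}
\int|w(\xi,\xi')|^{-2\alpha}A_o(\xi')^{\alpha-m}d\xi'=\mathrm{const}\cdot A_o(\xi)^{-\alpha},
\end{equation}
with a constant independent of $o$. Differentiating with the help of \eqref{deriv}, we get
$(m-\alpha)K_\alpha\omega=\alpha\omega$. The law of $D(\xi,\cdot)$ does not depend on $\xi$, and
$\alpha s'/2<m/2$. By Young's inequality, the kernels in question are therefore limits of bounded
kernels in the operator norm from $L^s$ to $L^{s'}$.
\end{proof}

\section{The extension problem for groups of Heisenberg type}\label{sec-ext}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
As in \cite{FGMT}, we read \eqref{ext} through the group Fourier transform. It replaces $|T|$ by
a number $\tau>0$ and $L$ by $(2i+n)\tau$, where $i=0,1,2,\dots$. Put
$B=i+\frac{n+1-\gamma}2>0$. Then $P_\gamma$ becomes $(2\tau)^\gamma\Gamma(B+\gamma)/\Gamma(B)$.

The normalized Laguerre functions $\psi_j\propto e^{-\tau q}L_j^{\nu-1}(2\tau q)$ form an
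orthonormal basis of $L^2(q^{\nu-1}dq)$. They are eigenfunctions of
$-q\partial_{qq}-\nu\partial_q+\tau^2q$ with eigenvalues $(2j+\nu)\tau$. The product in
$\mathcal A_\gamma$ therefore multiplies $\psi_j$ by $(2\tau)^N(B+j)_N>0$. Thus
$\mathcal A_\gamma$ is positive, and $\dot{\mathcal H}^\gamma$ embeds isometrically in the
$L^2$-space of coefficients with this weight. It is the whole of that space. Indeed, Schwartz
functions on $\overline\Omega$ lie in $\dot{\mathcal H}^\gamma$, as one sees by cutting off. They
include the functions obtained by applying a multiplier $\psi_j$ to a Schwartz function on $\GG$
whose $t$-frequencies lie in a compact subset of $\R^k\setminus\{0\}$, and these span a dense
subspace.

For fixed $(\tau,i)$, evaluation at $q=0$ is represented in the energy product by
$$g(q)=\sum_j\frac{\psi_j(0)\psi_j(q)}{(2\tau)^N(B+j)_N}
=\frac{(2\tau)^{-\gamma}}{\Gamma(\nu)}\sum_j\frac{e^{-\tau q}L_j^{\nu-1}(2\tau q)}{(B+j)_N}.$$
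We insert $\Gamma(N)/(B+j)_N=\int_0^1z^{B+j-1}(1-z)^{N-1}dz$ and use the generating function
$\sum z^jL_j^{\nu-1}(y)=(1-z)^{-\nu}e^{-yz/(1-z)}$. The $z$-integral converges in
$L^2(q^{\nu-1}dq)$. With $s=z/(1-z)$ we find
$$g(q)=\frac{(2\tau)^{-\gamma}}{\Gamma(\nu)\Gamma(N)}
\int_0^\infty\frac{e^{-\tau q(1+2s)}s^{B-1}}{(1+s)^{B+\gamma}}\,ds,\qquad
\frac1{g(0)}=\frac{\Gamma(\nu)\Gamma(N)}{\Gamma(\gamma)}\,
(2\tau)^\gamma\frac{\Gamma(B+\gamma)}{\Gamma(B)}.$$
The energy of $g$ is $g(0)$. Define $\mathcal E_\gamma$ by the multiplier $g(q)/g(0)$. The Schwarz
inequality and Plancherel's theorem then give Theorem \ref{thm2}, including the case of equality.

Up to a constant factor, $e^{\tau q}g$ is Tricomi's solution of Kummer's equation with parameters
$(B,1-\gamma)$ in the variable $2\tau q$. This means that
$$qg''+(1-\gamma)g'-\tau^2qg-(2i+n)\tau g=0,$$
which is \eqref{ext}. Solutions not proportional to $g$ grow exponentially, and uniqueness
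follows. Finally, $\Gamma(\gamma)q^\nu(-\partial_q)^Ng/g(0)$ equals the symbol of $P_\gamma$ times
$$y^\nu\int_0^\infty e^{-y(s+1/2)}\frac{(s+\frac12)^Ns^{B-1}}{(1+s)^{B+\gamma}}\,ds,
\qquad y=2\tau q .$$
Splitting the integral at $s=1$, we see that this factor is bounded uniformly in $y$ and $i$, and
that it tends to $\Gamma(\nu)$ as $y\to0$. Dominated convergence gives \eqref{DN}.
\end{proof}

\section{A subcritical inequality}\label{sec-sub}

Fix $0<\alpha<m/2$, with $p$ and $r$ as above. By Lemma \ref{first}, the symmetric nonnegative
kernel
$$G=\frac{x\,K_\alpha}{1-r}$$
satisfies $G1=1$. Put
$$\vartheta=\min(1,2\alpha),\qquad\alpha_1=\alpha-\frac\vartheta2,\qquad K=K_{\alpha_1},\qquad
\frac1{p_1}=1-\frac{\alpha_1}m=\frac1p+\frac\vartheta{2m}.$$
Throughout this section we assume that \eqref{HLSs} holds for $\alpha_1$, that is,
\begin{equation}\label{ind}
\la f,Kf\ra\le\|f\|_{p_1}^2 .
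\end{equation}
This is trivial for $\alpha\le1/2$, when $K=1$. Since the kernel $K$ is nonnegative, \eqref{ind}
implies $|\la f,Kg\ra|\le2\|f\|_{p_1}\|g\|_{p_1}$.

\begin{Prop}\label{key}
There is an absolute constant $n_0$ such that, if $n\ge n_0$ and \eqref{ind} holds, then
$\la f,Gf\ra\le\|f\|_p^2$ for all $f\ge0$. Equality holds only for constants.
\end{Prop}

\subsection{The error kernel}

Let $G_1=K$ if $\vartheta=1$, and $G_1=x^{1-\vartheta}/\int x^{1-\vartheta}d\sigma(\xi')$ if
$\vartheta<1$. In both cases
\begin{equation}\label{G1}
G_11=1,\qquad\la f,G_1f\ra\le\|f\|_{p_1}^2,\qquad G=e^{\vartheta\kappa}(1+\chi)^\vartheta G_1
\end{equation}
for some constant $\kappa$. To see the inequality for $\vartheta<1$, note that
$1-x^{1-\vartheta}$ is a power series in $\omega\cdot\omega'$ with nonnegative coefficients. So
$G_1$ is negative semidefinite on functions of mean zero, and $\la f,G_1f\ra\le\|f\|_1^2$.

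We have $0\le1+\chi\le2$ and $G_1\le C(1+\chi)^{1-\vartheta}K$. Also
$|z-z^{1-\vartheta}|\le2\vartheta|z-1|$ for $0\le z\le2$. Hence
$G_1|(1+\chi)^\vartheta-1|\le C\vartheta|\chi|K$. We integrate in $\xi'$ and use
Lemma \ref{geom}(ii), which gives $\EE|\chi|\le Ck/n$. The result is
$|e^{-\vartheta\kappa}-1|\le C\vartheta k/n$. Thus, with
$$E=\frac m\vartheta(G-G_1),$$
we have
\begin{equation}\label{E}
|\kappa|\le\frac{Ck}n,\qquad G\le CK,\qquad E1=0,\qquad|E|\le C(k+n|\chi|)K .
\end{equation}
By Lemma \ref{geom}(ii) and the Schur test,
\begin{equation}\label{Etail}
\big\|\,|E|\,1_{\{n|\chi|>\theta\}}\big\|_{L^2\to L^2}\le e^{-c\theta}
\qquad\text{for }\theta\ge\log^2n .
\end{equation}

\subsection{Cancellation in the error kernel}

The next lemma shows that $E$ is much smaller than \eqref{E} suggests, unless $r$ is very close
to $1$.

\begin{Lem}\label{cancel}
There is an absolute constant $\delta>0$ such that the following holds for large $n$. If
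$1-r\ge n^{-\delta}$ and $s=p+n^{-2\delta}$, then for all $g\in L^2$,
$$|\la g,Eg\ra|\le n^{-1/8}\big(\|g\|_s^2+e^{-n^\delta}\|g\|_2^2\big).$$
\end{Lem}

\begin{proof}
We write $O_*(a)$ for a quantity bounded by $Cn^{C\delta}a$, where $C$ does not depend on
$\delta$. We take $\delta$ small in terms of these finitely many constants, and then $n$ large.
For a kernel $R$, let $\tn R$ be the best constant in
$|\la g,Rg\ra|\le\tn R(\|g\|_s^2+e^{-n^\delta}\|g\|_2^2)$. By \eqref{ind}, the pointwise bound
$|R|\le aK$ implies $\tn R\le a$.

\smallskip
\emph{Step 1. Typical pairs.} Let $\hat d,\hat y,\hat Y,\hat y_*$ be the quotients of $d,y,Y,y_*$
by $|u||u'|$. Let $\mathcal G$ be the set of pairs with $|b|^2,|b'|^2\le n^{4\delta-1}$ and
\begin{equation}\label{typ}
|\hat y-r|,\ |\hat Y|,\ |\hat y_*|\le n^{4\delta-1/2}.
\end{equation}
We claim that
\begin{equation}\label{atyp}
\|K1_{\mathcal G^c}\|_{L^2\to L^2}\le e^{-n^{2\delta}}.
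\end{equation}
Under $\sigma$, the variable $|b|^2$ has the law $\Bt(\frac{k+1}2,n)$. So
$\mathcal B=\{|b|^2>n^{4\delta-1}\}$ has measure at most $e^{-cn^{4\delta}}$. Since
$\frac1p-\frac12\ge n^{-\delta}/4$, H\"older's inequality and \eqref{ind} give
$\|1_{\mathcal B}K\|_{L^2\to L^2}\le2e^{-cn^{3\delta}}$. For pairs with both points outside
$\mathcal B$ we apply Lemma \ref{geom} with exponent $\alpha_1$. Here $2\EE\beta=1-r+O(k/n)$.
Therefore \eqref{typ} holds as soon as $\varepsilon$ and $|\beta-\EE\beta|$ are at most
$n^{3\delta-1/2}$. This fails with probability at most $e^{-cn^{6\delta}}$, and the Schur test
completes the proof of \eqref{atyp}.

\smallskip
\emph{Step 2. Model kernels on $\Sp^{2n-1}$.} Fix $b,b'$. Then $\hat y,\hat Y,\hat y_*$ are
bilinear in the unit vectors $\hat u=u/|u|$ and $\hat u'=u'/|u'|$. We give $\Sp^{2n-1}$ its
normalized measure. For $0\le\lambda\le n^{1+3\delta}$ consider the kernel
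$$M_\lambda(\hat u,\hat u')=Z_\lambda^{-1}(1-\hat y)^{-2\alpha}e^{-\lambda|\hat Y|^2},$$
normalized to have integral one in each variable. The constant $Z_\lambda$ does not depend on
$b,b'$. It is finite because $m-2\alpha\ge n^{1-\delta}/2$. We claim:
\begin{enumerate}
\item[(a)] In each variable, $M_\lambda$ gives mass at most $e^{-n^{2\delta}}$ to the set where
\eqref{typ} fails.
\item[(b)] For any two such values $\lambda_0,\lambda_1$ and $g_1,g_2\in L^2(\Sp^{2n-1})$,
$$|\la g_1,(M_{\lambda_1}-M_{\lambda_0})g_2\ra|
\le O_*(n^{-1/2})\|g_1\|_s\|g_2\|_s+e^{-n^{2\delta}}\|g_1\|_2\|g_2\|_2 .$$
\end{enumerate}

Under $M_0$, the variable $(1-\hat y)/2$ has the law $\Bt(n-\frac12-2\alpha,n-\frac12)$, with
mean $\frac{1-r}2+O(k/n)$. Given $\hat y$, the vector $\hat Y/\sqrt{1-\hat y^2}$ is distributed
like $k$ coordinates of a uniform point of $\Sp^{2n-2}$, and $\hat y_*/\sqrt{1-\hat y^2}$ like one
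coordinate. Hence $|\hat y-r|$, $|\hat Y|$ and $|\hat y_*|$ are at most $n^{2\delta-1/2}$, except
with probability $e^{-cn^{4\delta}}$. Moreover $|\hat Y|\le1/n$ with probability at least
$n^{-Ck}$, so
\begin{equation}\label{Z}
Z_0/Z_\lambda\le n^{Ck}\le e^{C\log^2n}.
\end{equation}
Since $M_\lambda\le(Z_0/Z_\lambda)M_0$, this proves (a).

For (b), we use $\Psi(e_0)\hat u'$ as the second variable and again call it $\hat u'$. Let $\tau_0$
be a Gamma variable of shape $2\alpha$. Let $\tau\in\R^k$ be an independent centered Gaussian
vector with covariance $2\lambda$ times the identity. Then
\begin{equation}\label{mix}
M_\lambda=Z_\lambda^{-1}\,\EE\,e^{\la\hat u,\Sigma\hat u'\ra},\qquad
\Sigma=\tau_0+i\sum_{j=1}^k\tau_j\Psi(e_j)\Psi(e_0)^T .
\end{equation}
The pairing here is complex bilinear, and $\Sigma\Sigma^T$ is the scalar
$\Delta=\tau_0^2-|\tau|^2$. By the Funk--Hecke formula, the kernel $e^{\la\hat u,\Sigma\hat u'\ra}$
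maps a homogeneous harmonic polynomial $P$ of degree $j$ to the harmonic polynomial
$F_j(\Delta)\,P\circ\Sigma^T$, where
$$F_j(\Delta)=\sum_{l\ge0}\frac{\Delta^l}{2^{2l+j}\,l!\,(n)_{l+j}}.$$
For $\Delta\ge-n^{3/2}$ all $F_j$ are positive, and uniformly in $j$ and $\Delta$,
\begin{equation}\label{ratio}
\varrho_j:=\frac{F_{j+1}}{F_j}=\frac{1+O(n^{-1/2})}{n+j+\sqrt{(n+j)^2+\Delta}}.
\end{equation}
For $\Delta=z^2>0$ this follows from the bounds for modified Bessel functions \cite{Am},
$$\frac1{l+1+\sqrt{(l+1)^2+z^2}}\le\frac{I_{l+1}(z)}{zI_l(z)}\le\frac1{l+\sqrt{l^2+z^2}},$$
with $l=n+j-1$. For $\Delta\le0$ we use the recurrence $F_j=2(n+j)F_{j+1}+\Delta F_{j+2}$. For
large $j$ we have $F_j>0$ and $0<\varrho_j\le1/n$. Downward induction preserves these
properties and gives $2(n+j)-\sqrt n\le1/\varrho_j\le2(n+j)$ for all $j$.

Let $\bar\tau=2nr/(1-r^2)$, which equals $\frac nm\cdot\frac{2\alpha}{1-r}$. Call $(\tau_0,\tau)$
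good if $|\tau_0-\bar\tau|+|\tau|\le n^{1/2+5\delta}$. The kernel $e^{\la\hat u,\Sigma\hat u'\ra}$
has modulus $e^{\tau_0\hat y}$, so its norm on $L^2$ is at most $F_0(\tau_0^2)$. Under the
probability weight $F_0(\tau_0^2)/Z_0$, the variable $\tau_0$ is distributed as a Gamma variable
of shape $2\alpha$ divided by $1-\hat y$, where $\hat y$ is independent and distributed according
to $M_0$. The concentration bounds show that under this weight $(\tau_0,\tau)$ is good, except
with probability $e^{-cn^{4\delta}}$. By \eqref{Z}, the parameters that are not good contribute to
\eqref{mix} an operator of norm at most $e^{-n^{3\delta}}$ on $L^2$.

The rest of \eqref{mix} is a mixture, with positive weights, of the kernels
$Q_\Sigma=e^{\la\hat u,\Sigma\hat u'\ra}/F_0(\Delta)$ with good parameters. Applying it to
constants, we see that the total weight differs from $1$ by at most $e^{-n^{3\delta}}$.

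Identify harmonic polynomials of degree $j$ with trace-free symmetric tensors. The $L^2$-norm is
then a multiple of the tensor norm, and $Q_\Sigma$ acts as $\bigotimes_{l<j}(\varrho_l\Sigma)$.
Since $\bar\tau/(n+\sqrt{n^2+\bar\tau^2})=r$, we get from \eqref{ratio}, for good parameters,
$$\|\varrho_l\Sigma\|\le r+O_*(n^{-1/2}),\qquad\|\varrho_l\Sigma-r\|\le(l+1)\,O_*(n^{-1/2}).$$
Let $\Pi$ be the operator that multiplies harmonics of degree $j$ by $r^j$. On these harmonics
$$\|Q_\Sigma-\Pi\|\le j^2\,O_*(n^{-1/2})\big(r+O_*(n^{-1/2})\big)^{j-1}\le O_*(n^{-1/2})(s-1)^j,$$
because $s-1=r+n^{-2\delta}$. Beckner's hypercontractivity theorem for the Poisson kernel
\cite{Be} states that $\sum_j(s-1)^j\|g^{(j)}\|_2^2\le\|g\|_s^2$ for $1<s\le2$, where $g^{(j)}$
are the spherical harmonic components of $g$. So $Q_\Sigma-\Pi$ has norm $O_*(n^{-1/2})$ from
$L^s$ to $L^{s'}$. As $\Pi$ does not depend on $\lambda$, claim (b) follows.

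\smallskip
\emph{Step 3. Comparison with the model.} On $\mathcal G$ we have $\hat d-1=O_*(1/n)$ and
$\sin\phi=O_*(1/n)$. Put $\Theta=m|\hat Y|^2/(2(1-r)^2)$, which is $O_*(1)$ there. By \eqref{Dx},
$m\chi=-\Theta+O_*(n^{-1/2})$ on $\mathcal G$.

We also have $G_1=(1+O_*(n^{-1/2}))K$ on $\mathcal G$. This is trivial for $\vartheta=1$. For
$\vartheta<1$ we have $r=O(1/n)$, so $x=1+O_*(n^{-1/2})$ on $\mathcal G$, and
$|\int x^{1-\vartheta}-1|\le\int|x-1|\le n^{-1/2}$. Now \eqref{G1} yields
\begin{equation}\label{Eexp}
E=\big(m\kappa-\Theta+O_*(n^{-1/2})\big)K\qquad\text{on }\mathcal G .
\end{equation}
Furthermore, on $\mathcal G$,
$$\log D=2\log(|u||u'|)+\frac{2(\hat d-1)}{1-r}+2\log(1-\hat y)+\frac{|\hat Y|^2}{(1-r)^2}
+O_*(n^{-3/2}).$$
The first two terms depend only on $(b,b')$, and $(1-\hat y)^\vartheta$ is constant up to a factor
$1+O_*(n^{-1/2})$. So there is a function $\mathcal N(b,b')\ge0$ such that
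$$K=\big(1+O_*(n^{-1/2})\big)\,\mathcal NM_{\lambda_0}\quad\text{on }\mathcal G,\qquad
\lambda_0=\frac{\alpha_1}{(1-r)^2}.$$
We take $\mathcal N=0$ if one of the two points lies in $\mathcal B$. By (a), $\mathcal N$ is at
most twice the average of $K$ over $\hat u,\hat u'$. Hence $\la\psi,\mathcal N\psi\ra\le2\|\psi\|_p^2$
for functions $\psi$ of $b$. We apply this with $\psi(b)$ equal to the $L^s$-norm or the
$L^2$-norm of $g$ on the fiber over $b$. Then (a) and (b) give
$$\tn{1_{\mathcal G}\,\mathcal N(M_{\lambda_1}-M_{\lambda_0})}=O_*(n^{-1/2}),\qquad
\lambda_1=\lambda_0+\frac{m\,n^{-1/4}}{2(1-r)^2}.$$
We have $M_{\lambda_0}e^{-\Theta/n^{1/4}}=z_0M_{\lambda_1}$ with the constant
$z_0=Z_{\lambda_1}/Z_{\lambda_0}\le1$. It follows that
$$\tn{1_{\mathcal G}K(e^{-\Theta/n^{1/4}}-z_0)}=O_*(n^{-1/2}).$$
Expand the exponential to first order and multiply by $n^{1/4}$. This gives
$\tn{1_{\mathcal G}K(\Theta-z_1)}=O_*(n^{-1/4})$ for a constant $z_1$. By \eqref{Eexp},
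\eqref{atyp} and $|E|\le CnK$, there is a constant $z_2$ with
$$\tn{E-z_21_{\mathcal G}K}=O_*(n^{-1/4}).$$
Testing with $g=1$ and using $E1=0$, we find $z_2=O_*(n^{-1/4})$. Thus $\tn E=O_*(n^{-1/4})$, which
is at most $n^{-1/8}$.
\end{proof}

\subsection{The entropy of a maximizer}

We now show that a maximizer has entropy zero. Its moderate and its large values are treated
separately, somewhat as in the local stability analysis of \cite{DEFFL}.

\begin{proof}[Proof of Proposition \ref{key}]
Since $G\le CK$ and $p>p_1$, Lemma \ref{first} shows that $\la f,Gf\ra$ attains its maximum
$\Lambda\ge1$ among the $f\ge0$ with $\|f\|_p=1$. We must show that every maximizer $f$ equals
$1$. It satisfies $Gf=\Lambda f^r$, so $f>0$. By \eqref{ind} we have $f^r\in L^{p_1'}$, and
$rp_1'>p$. Put
$$\rho=f^p,\qquad\ell=\log\rho,\qquad d\mu=\rho\,d\sigma,\qquad
H=\int\ell\,d\mu=\int\Phi(\rho)\,d\sigma<\infty,$$
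where $\Phi(\rho)=\rho\log\rho-\rho+1\ge0$. The probability measure
$d\pi=\Lambda^{-1}ff'G\,d\sigma\,d\sigma'$ is symmetric, and both its marginals are $\mu$. Since
$\Phi\ge\rho(\ell-1)$,
\begin{equation}\label{cheb}
\mu(\ell>a)\le\frac H{a-1},\qquad\int_{\{\ell>a\}}\ell\,d\mu\le\frac{aH}{a-1}\qquad(a>1).
\end{equation}

Let $\ell_0=\log^3n$, $S=\{\ell>\ell_0\}$, $f_0=f1_{S^c}$ and $g=f_0-1$. For $p\le s\le2$,
\begin{equation}\label{gH}
\|g\|_s^2\le\|1+f_0\|_s^{2-s}\int g^2(1+f_0)^{s-2}\,d\sigma\le Ce^{2(s-p)\ell_0}H .
\end{equation}
The first inequality is H\"older's. For the second, note that $\|f_0\|_s\le e^{(s-p)\ell_0}$ and
that the integrand is at most $Ce^{(s-p)\ell_0}\Phi(\rho)$. One checks the latter separately on
$\{f\le2\}$, on $\{f>2\}\setminus S$ and on $S$.

\smallskip
\emph{Step 1. The gain.} Write $\bar\ell=(\ell+\ell')/2$, and let $\mathcal R$ be the set of pairs
with at least one point in $S$. Applying \eqref{G1} to $\rho^{1/p_1}$, we get
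$$\iint ff'\big(G_1e^{\vartheta\bar\ell/m}-G\big)\le1-\Lambda\le0 .$$
The inequality $e^z\ge1+z$, used in two ways, gives
$$\frac m\vartheta\big(G_1e^{\vartheta\bar\ell/m}-G\big)\ge
G\bar\ell-E\Big(1+\frac{\vartheta\bar\ell}m\Big),\qquad
\frac m\vartheta\big(G_1e^{\vartheta\bar\ell/m}-G\big)\ge G\,(\bar\ell-m\kappa-m\chi_+).$$
We use the first bound off $\mathcal R$ and the second on $\mathcal R$. We have $E1=0$ and
$\Lambda\ge1$, and $m|\kappa|\pi(\mathcal R)\le CkH/\ell_0$. Therefore
\begin{equation}\label{main}
H\le|\la g,Eg\ra|+\frac1m|\la f_0\ell,Eg\ra|+\int_{\mathcal R}m\chi_+\,d\pi+o(1)H .
\end{equation}

\smallskip
\emph{Step 2. The first two terms on the right of \eqref{main} are $o(1)H$.} We have
$|f_0\ell|\le C\ell_0|g|$. By \eqref{E} and \eqref{Etail} with $\theta=\log^4n$, the second term is
at most
$$\frac{C\ell_0}m\big(\theta\|g\|_p^2+e^{-c\theta}\|g\|_2^2\big),$$
which is $o(1)H$ by \eqref{gH}. If $1-r\ge n^{-\delta}$, then the first term is $o(1)H$ by
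Lemma \ref{cancel} and \eqref{gH}.

Suppose now that $1-r=2-p<n^{-\delta}$. Then $\|g\|_2^2\le CH$ by \eqref{gH}. Where
$n|\chi|\le\log^2n$, we have $|E|\le C(\log^2n)G$ by \eqref{G1}. Since
$\la g,Eg\ra=-\frac12\iint(g-g')^2E$, estimate \eqref{Etail} gives
\begin{equation}\label{dir}
|\la g,Eg\ra|\le C\log^2n\iint(f_0-f_0')^2G+o(1)H .
\end{equation}
Let $f_1=\min(f,e^{\ell_0/p})$ and $a=(1-r)/p$. Then $e^{a\ell_0}\le2$. The Euler--Lagrange
equation yields
\begin{align*}
\frac12\iint(f_1-f_1')^2G&\le\frac12\iint(f_1-f_1')(f-f')G=\int f_1(f-\Lambda f^r)\\
&\le\int\big[f_1(f-f^r)-a(\rho-1)\big].
\end{align*}
Off $S$ the last integrand is $\rho^{1+a}-1-(1+a)(\rho-1)$. Comparing second derivatives, we see
that it is at most $Ca\Phi(\rho)$. On $S$ it is at most
$af_1f\ell\le ae^{a\ell_0}\rho\ell\le Ca\Phi(\rho)$. Finally,
$\|f_1-f_0\|_2^2\le e^{a\ell_0}\mu(S)\le CH/\ell_0$. So the double integral in \eqref{dir} is at
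most $C(n^{-\delta}+\log^{-3}n)H$, and again $|\la g,Eg\ra|=o(1)H$.

\smallskip
\emph{Step 3. Large values.} Fix a small $\epsilon>0$. The constants $C$ do not depend on
$\epsilon$, but $o(1)$ may. If $1-r>\epsilon$, let $\mathcal R_2$ be the part of $\mathcal R$ where
$\min(\ell,\ell')>\epsilon\max(\ell,\ell')$. Otherwise let $\mathcal R_2=\emptyset$. Put
$\mathcal R_1=\mathcal R\setminus\mathcal R_2$.

On $\mathcal R_1\cap\{\ell\ge\ell'\}$ we have $\xi\in S$ and $\ell'-r\ell\le\epsilon\ell$. As
$ff'=\rho\,e^{(\ell'-r\ell)/p}$, it follows that $d\pi\le Ce^{\epsilon\ell}K\,d\mu\,d\sigma'$ on
this set. We integrate the inequality
$$cn\chi_+\le\epsilon\ell+Ck+e^{cn\chi_+-\epsilon\ell-Ck}$$
and use Lemma \ref{geom}(ii) for the last term. By symmetry and \eqref{cheb},
\begin{equation}\label{R1}
\int_{\mathcal R_1}m\chi_+\,d\pi\le C\int_S(\epsilon\ell+k)\,d\mu\le\big(C\epsilon+o(1)\big)H .
\end{equation}

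On $\mathcal R_2$ the constants matter. We may assume that $P=\pi(\mathcal R_2)>0$.
Lemma \ref{geom}(i) and $p\ge1$ give
$$\eta^2+\frac{|b|^2+|b'|^2}p\ge2\sqrt{\frac2p}\,\chi_+\ge\sqrt2\cdot\frac2p\,\chi_+ .$$
For large $n$ we have $\frac4{3\sqrt2}m\le0.95\,n$. Let $\psi=e^{0.95n|b|^2/p}$. Then
Lemma \ref{geom}(i), \eqref{ind} and \eqref{beta} show that
$$\int\exp\Big[\frac2p\Big(\frac43m\chi_+-\bar\ell\Big)\Big]d\pi
\le C\iint K\,e^{0.95n\eta^2}\psi\psi'\le C^k\|\psi\|_p^2\le C^k .$$
By Jensen's inequality on $\mathcal R_2$,
$$\int_{\mathcal R_2}\Big(\frac43m\chi_+-\bar\ell\Big)d\pi\le P\log\frac{C^k}P .$$
Let $S_1=\{\ell>\epsilon\ell_0\}$, so that $\mathcal R_2\subset S_1\times S_1$. The definition of
$\Lambda$, applied to $f1_{S_1}$, gives $P\le\mu(S_1)^{2/p}$. Here $2/p\ge1+\epsilon/2$. So
$P\log(C^k/P)\le C_\epsilon k\,\mu(S_1)$, which is $o(1)H$ by \eqref{cheb}. Also
$\int_{\mathcal R_2}\bar\ell\,d\pi\le\int_{S_1}\ell\,d\mu\le(1+o(1))H$. Therefore
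\begin{equation}\label{R2}
\int_{\mathcal R_2}m\chi_+\,d\pi\le\Big(\frac34+o(1)\Big)H .
\end{equation}

Inserting Step 2, \eqref{R1} and \eqref{R2} into \eqref{main}, we arrive at
$H\le(\frac34+C\epsilon+o(1))H$. We choose $\epsilon$ small and then $n_0$ large, both
independently of $\GG$ and $\alpha$. Then $H=0$, that is, $f=1$.
\end{proof}

\section{Sharp Sobolev trace inequalities}\label{sec-sharp}

\begin{proof}[Proof of Theorem \ref{thm4}]
We argue by induction on $\lceil2\alpha\rceil$. So \eqref{ind} holds, and Proposition \ref{key}
is available.

Let $p\le s<2$. Suppose that $f\ge0$ maximizes $\la f,K_\alpha f\ra$ subject to $\|f\|_s=1$, and
that
\begin{equation}\label{bal}
\int f^s\omega\,d\sigma=0 .
\end{equation}
As in \cite{FL}, the second variation along $f(1+\epsilon\omega_i)$ gives
$$\la f\omega_i,K_\alpha(f\omega_i)\ra\le(s-1)\la f,K_\alpha f\ra\int f^s\omega_i^2\,d\sigma.$$
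We sum over $i$ and recall that $\omega\cdot\omega'=1-x$ and $1-r=2-p$. With
Proposition \ref{key} we obtain
\begin{equation}\label{chain}
(2-s)\la f,K_\alpha f\ra\le(2-p)\la f,Gf\ra\le(2-p)\|f\|_p^2\le2-p .
\end{equation}

For $s>p$ a maximizer exists by Lemma \ref{first}. It satisfies \eqref{bal} automatically, by the
argument of \cite{HW,QY}. Indeed, translations and $L^p$-isometric dilations of
$\varphi=fA^{\alpha-m}$ leave $\la f,K_\alpha f\ra$ unchanged. They replace $\int f^s\,d\sigma$ by
$\int f^s(A_o/A)^{m(s/p-1)}d\sigma$, $o\in\Omega$. The latter is therefore minimal at $o=(0,1)$,
and \eqref{deriv} gives \eqref{bal}. Thus
$\la f,K_\alpha f\ra\le\frac{2-p}{2-s}\|f\|_s^2$ for all $f$. Letting $s\downarrow p$ for bounded
$f\ge0$, and then using monotone convergence, we obtain \eqref{HLSs}. Constants give equality.

Now let $f$ give equality, with $\|f\|_p=1$. The kernel is positive, so $f$ has one sign, say
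$f\ge0$. We center $f$ as in \cite{ZY}. Let
$$F(o)=\int f^p\log(A_o/A)\,d\sigma,\qquad R(o)=\frac{(1+q+|\zeta(\xi_0)|)^2}q .$$
The quasi-triangle inequality for the gauge gives $|\log(A_o/A)|\le\log R(o)+C$. Consider a
sequence of points $o$ that leaves every compact subset of $\Omega$. Along a subsequence, either
$q+|\zeta(\xi_0)|\to\infty$, or $q\to0$ and $\xi_0$ converges. In both cases $R(o)\to\infty$ and
$\log(A_o/A)/\log R(o)\to1$ almost everywhere. By dominated convergence $F(o)\to\infty$. So $F$
attains its minimum. After a translation and a dilation of $\varphi$, the minimum is at
$o=(0,1)$. Then \eqref{bal} holds with $s=p$, and \eqref{chain} is a chain of equalities. By
Proposition \ref{key}, $f=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\alpha=(m-\gamma)/2$, so that $p'=2^*$. For $0<\gamma<n+1$ the fundamental solution of
$P_\gamma$ is known; see \cite{RT} and \cite[Lemma 2.2]{WY}. In our normalization,
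$$P_\gamma^{-1}\varphi(\xi)=\frac{\Gamma(\frac{m-\gamma}2)\Gamma(\frac{n+1-\gamma}2)}
{2^{\gamma+1}\pi^{n+\frac{k+1}2}\Gamma(\gamma)}\int\frac{\varphi(\xi')}{|w(\xi,\xi')|^{2\alpha}}\,d\xi'.$$
Since $|\Sp^{2n+k}|=2\pi^{n+\frac{k+1}2}/\Gamma(n+\frac{k+1}2)$, Theorem \ref{thm4} says that
$\int\varphi P_\gamma^{-1}\varphi\le S_\gamma^{-1}\|\varphi\|_p^2$. Hence
$$\Big(\int f\varphi\,d\xi\Big)^2\le a_\gamma[f]\int\varphi P_\gamma^{-1}\varphi\,d\xi
\le S_\gamma^{-1}a_\gamma[f]\,\|\varphi\|_p^2,$$
which is the first inequality in \eqref{sob}. Equality holds there exactly when
$\varphi=|f|^{2^*-2}f$ is optimal in \eqref{HLS} and $f$ is a multiple of $P_\gamma^{-1}\varphi$.
The first condition means that $f$ is a multiple of some $A_o^{-\alpha}$, and the second then
holds by \eqref{bubble}. The assertions about $U$ follow from Theorem \ref{thm2}.
\end{proof}

\section{Further studies}\label{sec-further}

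We expect Theorems \ref{thm3} and \ref{thm4} to hold on every group of Heisenberg type. Our proof
does not reach the finitely many groups with $n<n_0$. The constant $n_0$ is effective, but we have
not computed it, and the estimates above would make it very large. The essential use of the
dimension is in Proposition \ref{key}. On any group where the conclusion of that proposition
holds, Section \ref{sec-sharp} applies without change.

For $\alpha>(k-1)/2$, which is the range needed for Theorem \ref{thm3}, the kernel in \eqref{HLS}
is positive definite. The Schwarz inequality then gives the version of \eqref{HLS} with two
different functions, with the same constant. For smaller $\alpha$ we have proved only the
one-function inequality stated in Theorem \ref{thm4}.

Finally, we may differentiate $\la\rho^{1/p},K_\alpha\rho^{1/p}\ra\le1$ at $\alpha=0$. For
$n\ge n_0$ and every bounded probability density $\rho$, this gives the sharp logarithmic
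inequality
$$\iint\rho\rho'\log\frac1D\,d\sigma\,d\sigma'\le\iint\log\frac1D\,d\sigma\,d\sigma'
+\frac2m\int\rho\log\rho\,d\sigma .$$

\end{document}
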